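\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\ee}{\mathfrak{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Quasiplatonic surfaces and first eigenfunctions]{Minimal immersions by first eigenfunctions of quasiplatonic Riemann surfaces.\\ The sharp threshold $24(\gamma-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

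\begin{document}

\begin{abstract}
Ros proved that a Riemann surface of genus $\gamma\geq3$ with at least $40(\gamma-1)$ automorphisms has an equivariant, unbranched conformal minimal immersion into a sphere by first eigenfunctions. We find the sharp form of this theorem. The conclusion holds for all surfaces with more than $24(\gamma-1)$ automorphisms, with exactly two exceptions, and it fails for infinitely many surfaces with $24(\gamma-1)$ automorphisms. If branch points are allowed, it holds for every quasiplatonic surface.

We also prove that the supremum of the normalized first eigenvalue in genus $\gamma$ is asymptotic to $\pi\gamma$, and that the minimal immersion of the Klein quartic in $S^7$ is an embedding.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $\gamma$. A nonconstant conformal harmonic map $f:\Sigma\to S^n(1)\subset\R^{n+1}$ is called a \emph{branched minimal immersion}. The induced metric $ds^2$ has cone points at the zeros of $df$, and $\Delta f+2f=0$. We say that $f$ is \emph{by first eigenfunctions} if $\lambda_1(ds^2)=2$, and that it is \emph{full} if its image spans $\R^{n+1}$.

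These maps are tied to the functional $\bar\lambda_1(ds^2)=\lambda_1(ds^2)\Area(ds^2)$. Write $\Lambda_1(\Sigma)$ for its supremum over the conformal metrics on $\Sigma$, and $\Lambda_1(\gamma)$ for the supremum of $\Lambda_1(\Sigma)$ in genus $\gamma$. A minimal immersion by first eigenfunctions induces a metric that is critical for $\bar\lambda_1$, Nadirashvili \cite{nadir}, and attains $\Lambda_1(\Sigma)$, Li and Yau \cite{liyau}. One would like to know which Riemann surfaces carry such an immersion, and when it is free of branch points.

Symmetry is a source of examples. Karpukhin, Kusner, McGrath and Stern \cite{kkms} and Vinokurov \cite{vino} developed the maximization of $\bar\lambda_1$ among metrics invariant under a finite group. Using their work, Ros \cite[Theorem 1]{ros} obtained an equivariant unbranched minimal immersion by first eigenfunctions when $\gamma\geq3$ and the group $G=\Aut(\Sigma)$ of holomorphic automorphisms has one of the three largest possible orders, $84(\gamma-1)$, $48(\gamma-1)$ or $40(\gamma-1)$. Our first result shows exactly how far the order can be lowered.

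\begin{theorem}\label{main}
Let $\Sigma$ be a compact Riemann surface of genus $\gamma\geq2$ and $G=\Aut(\Sigma)$.
\begin{itemize}
\item[i)] Assume that $|G|>24(\gamma-1)$ and that $\Sigma$ is neither the Bolza curve $y^2=x(x^4-1)$ nor the icosahedral curve $y^2=x(x^{10}+11x^5-1)$. Then $\Sigma$ has a $G$-equivariant, unbranched conformal minimal immersion $f:\Sigma\to S^n(1)$ by first eigenfunctions. If $|G|\neq40(\gamma-1)$, the differential $\Omega_2(f)=\langle f_{zz},f_{zz}\rangle dz^4$ is zero.
\item[ii)] These two curves, and infinitely many surfaces with $|G|=24(\gamma-1)$, have no unbranched conformal minimal immersion into a sphere by first eigenfunctions, equivariant or not.
\end{itemize}
\end{theorem}

The surface $\Sigma$ is \emph{quasiplatonic} if $\Sigma/G$ is a sphere and $\Sigma\to\Sigma/G$ has three branch values. This class consists of the surfaces that underlie regular maps and hypermaps, and it contains the Fermat curves and the modular curves $X(N)$ of genus at least two. Let $\oo(G)$ be the number of points of the smallest orbit of $G$. The general form of Ros's theorem assumes $\oo(G)>4(\gamma-1)$, a condition satisfied by four signatures. For existence we remove this condition. For the absence of branch points we halve it, which gives thirteen signatures.

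\begin{theorem}\label{quasi}
Let $\Sigma$ be a quasiplatonic surface of genus $\gamma\geq2$ and $G=\Aut(\Sigma)$. There is a full $G$-equivariant branched minimal immersion $f:\Sigma\to S^n(1)$, $n\geq2$, by first eigenfunctions. Every such map has the following properties.
\begin{itemize}
\item[i)] $\Lambda_1(\Sigma)=2\Area(f)$. If $n\geq3$, the induced metric is, up to scale, the only conformal metric that attains $\Lambda_1(\Sigma)$.
\item[ii)] If the signature of $G$ is $(2,3,r)$ or $(3,3,r)$, then $\Omega_2(f)=0$.
\item[iii)] If $\oo(G)>2(\gamma-1)$, then either $f$ is unbranched or $n=2$. The second case occurs for only finitely many surfaces.
\end{itemize}
There are infinitely many quasiplatonic surfaces with $\oo(G)=2(\gamma-1)$ for which $n\geq 3$ and $f$ is branched.
\end{theorem}

The main new tool is Theorem \ref{gap}, which needs no symmetry: a branched minimal immersion by first eigenfunctions is either totally geodesic or has average Gauss curvature at most $1/2$.

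The finiteness in iii) depends on the growth of $\Lambda_1(\gamma)$. Yang and Yau \cite{yy} showed that $\limsup\Lambda_1(\gamma)/\gamma\leq4\pi$. The constant was lowered to about $3.416\pi$ by Karpukhin and Vinokurov \cite{kv} and to $4(3-\sqrt5)\pi\approx3.056\pi$ by Ros \cite{roslarge}, which is the best bound known to us. We need a constant below $8\pi/5$, and we obtain the optimal one.

\begin{theorem}\label{growth}
There is a universal constant $C$ such that, for all $\gamma\geq2$ and $R>0$,
\begin{equation}\label{growthineq}
\Lambda_1(\gamma)\leq\pi(\gamma-1)\Big(1+\frac{4\pi^2}{R^2}\Big)+Ce^R.
\end{equation}
Moreover, $\displaystyle\lim_{\gamma\to\infty}\Lambda_1(\gamma)/\gamma=\pi$.
\end{theorem}

The lower bound in this limit is not ours. It comes from the hyperbolic surfaces with $\lambda_1\to1/4$ of Hide and Magee \cite{hm} and Anantharaman and Monk \cite{am}.

Our last result concerns the Klein quartic $\K$. Ros \cite[Theorem 2]{ros} proved that its equivariant minimal immersion by first eigenfunctions is unique and is full in $S^7(1)$. His area bound excludes triple points. We exclude double points as well.

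\begin{theorem}\label{klein}
The equivariant minimal immersion by first eigenfunctions $f:\K\to S^7(1)$ is an embedding.
\end{theorem}

\section{Triangular automorphism groups}

Let $\gamma\geq2$. A group $G\leq\Aut(\Sigma)$ is \emph{triangular} with \emph{signature} $(p,q,r)$, $p\leq q\leq r$, if $\Sigma/G$ is a sphere and the projection has three branch values, with ramification indices $p,q,r$. Then $G$ is generated by three elements of orders $p,q,r$ whose product is $1$, and each of them generates the stabilizer of a point. There are three orbits of sizes $|G|/p$, $|G|/q$, $|G|/r$, and all other orbits are free. The Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
2(\gamma-1)=|G|\Big(1-\frac1p-\frac1q-\frac1r\Big).
\end{equation}
We define the \emph{excess} of $G$ by
\[
\ee(G)=\oo(G)-2(\gamma-1)=|G|\Big(\frac1p+\frac1q+\frac2r-1\Big).
\]
It is positive exactly when $1/r<1-1/p-1/q<2/r$. The solutions of these inequalities are the following.
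\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c}
\text{Signature}&\frac{|G|}{\gamma-1}&\frac{\ee(G)}{\gamma-1}\\[2pt]\hline
(2,3,7)&84&10\\
(2,3,8)&48&4\\
(2,4,5)&40&6\\
(2,3,9)&36&2\\
(2,3,10)&30&1\\
(2,3,11)&132/5&2/5\\
\multicolumn{3}{c}{}
\end{array}
\qquad\quad
\begin{array}{c|c|c}
\text{Signature}&\frac{|G|}{\gamma-1}&\frac{\ee(G)}{\gamma-1}\\[2pt]\hline
(3,3,4)&24&4\\
(2,4,6)&24&2\\
(2,5,5)&20&2\\
(2,4,7)&56/3&2/3\\
(3,3,5)&15&1\\
(2,5,6)&15&1/2\\
(3,4,4)&12&1
\end{array}
\end{equation}
Any group of automorphisms with $|G|>24(\gamma-1)$ is triangular and belongs to the left half of the table, Breuer \cite[Lemma 3.18]{breuer}.

\begin{remark}\label{low}
The automorphism groups in genus $2$ and $3$ are classified, see \cite{broughton,mssv}. If $\gamma\leq3$ and the full group $\Aut(\Sigma)$ appears in (\ref{table}), then its signature is $(2,3,7)$, $(2,3,8)$ or $(2,4,6)$. The only surface of genus $2$ with more than $24$ automorphisms is the Bolza curve.
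\end{remark}

The three signatures with $\ee(G)<\gamma-1$ require some information on the quotients of $G$.

\begin{lemma}\label{groups}
Let $G$ be triangular.
\begin{itemize}
\item[i)] If the signature is $(2,3,11)$, every nontrivial quotient of $G$ is perfect and has order divisible by $11$. Moreover, $\gamma\geq26$.
\item[ii)] If the signature is $(2,4,7)$ or $(2,5,6)$ and $|G|<600$, every solvable quotient of $G$ has order at most $2$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The group is perfect because $2,3,11$ are pairwise coprime. A quotient in which the generator of order $11$ is trivial is itself trivial. So $G$ maps onto a nonabelian simple group of order divisible by $11$. Such a group has at least $660$ elements, and (\ref{table}) gives $\gamma\geq26$.

ii) The generators have orders $2,2\ell,k$, where $(\ell,k)=(2,7)$ or $(3,5)$. Hence $|G/G'|\leq2$. If $|G/G'|=2$, then $G'$ has signature $(\ell,k,k)$ and $|G'/G''|$ divides $k$. Therefore, if $G$ has a solvable quotient of order larger than $2$, then $H=G''$ has as quotient $G/H$ the dihedral group of order $2k$.

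In this case the generators of orders $2$ and $2\ell$ map to reflections, and $\Sigma/H$ is a sphere. The covering $\Sigma\to\Sigma/H$ has $k$ branch values, all of index $\ell$, and $G/H$ permutes them as the vertices of a regular $k$-gon. Thus $H/H'$ is a quotient of the $G/H$-module $\mathbb F_\ell^k/\langle(1,\dots,1)\rangle$. Over the algebraic closure, this module is the sum of the $k-1$ nontrivial characters of $\Z_k$. Since $\ell$ and $-1$ generate $\Z_k^\times$, the Frobenius map and the reflections permute these characters transitively, and so the module is irreducible. Consequently, either $|H|\geq\ell^{k-1}\geq64$, or $H$ is a nontrivial perfect group and $|H|\geq60$. This gives $|G|\geq120k\geq600$, a contradiction.
\end{proof}

\section{The first eigenvalue and its eigenfunctions}

The conformal metrics in this paper have the form $ds^2=\varrho\,ds_0^2$, where $ds_0^2$ is a smooth metric and $\varrho\geq0$ is a smooth function with finitely many zeros. Allowing zeros does not change $\Lambda_1(\Sigma)$, as one sees by replacing $\varrho$ with $\varrho+\varepsilon$. For a measure $\mu$ and a scalar or vector valued function $u$, put $\Var_\mu(u)=\min_c\int|u-c|^2d\mu$. If $\mu$ is the area measure of $ds^2$, then $\lambda_1(ds^2)$ is the best constant in
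\begin{equation}\label{poincare}
\lambda_1\Var_\mu(u)\leq\int_\Sigma|\nabla u|^2dA,
\end{equation}
and the right-hand side depends only on the conformal structure.

We use Hersch's lemma \cite{hersch,liyau} several times: a finite measure without atoms on a unit sphere can be moved by a conformal transformation so that its center of mass is the origin. We also need the following two groups of results.

\begin{theorem}[\cite{liyau,mr,ckm}]\label{unique}
Every branched minimal immersion $f:\Sigma\to S^n(1)$ satisfies $\Lambda_1(\Sigma)\leq2\Area(f)$, with equality if $f$ is by first eigenfunctions. If $f$ is by first eigenfunctions and full, and $n\geq3$, then its induced metric is the only conformal metric, up to scale, that attains $\Lambda_1(\Sigma)$.
\end{theorem}

\begin{theorem}\label{bounds}
Let $d_\gamma=\lfloor(\gamma+3)/2\rfloor$.
\begin{itemize}
\item[i)] {\rm(Brill--Noether; Yang and Yau \cite{yy}.)} Every $\Sigma$ of genus $\gamma$ has a nonconstant holomorphic map to $S^2(1)$ of degree at most $d_\gamma$. Hence $\Lambda_1(\gamma)\leq8\pi d_\gamma$.
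\item[ii)] {\rm(Karpukhin \cite{karpukhin}; Ros \cite{rosonesided} for $\gamma=4$.)} If $\gamma\geq3$, no holomorphic map $\Sigma\to S^2(1)$ of degree $d_\gamma$ is by first eigenfunctions.
\item[iii)] {\rm(Karpukhin and Vinokurov \cite[Proposition 3.1]{kv}.)} If $n\geq1$, $|a|\leq1/\sqrt{2n(n+1)}$ and $d=\lceil\frac{n\gamma}{n+1}\rceil+n$, then
\[
\Lambda_1(\gamma)\leq8\pi\,\frac{(1-2a)^2d+2a^2(d+\gamma-1)}{(1-2a)^2+\frac{n-1}{n+1}}.
\]
\end{itemize}
\end{theorem}

For $n=4$ and $a=3/20$, the bound in iii) is $8\pi(107d+9(\gamma-1))/218$. It is less than $4\pi(\gamma-1)$ when $107d<100(\gamma-1)$. This holds for $(\gamma,d)=(41,37)$ and $(42,38)$, and it holds for $\gamma\geq43$ because $d\leq(4\gamma+24)/5$. Thus
\begin{equation}\label{41}
\Lambda_1(\gamma)<4\pi(\gamma-1)\qquad\text{for }\gamma\geq41.
\end{equation}

The next lemma is the usual equality case of the Yang--Yau argument.

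\begin{lemma}\label{strict}
Let $f:\Sigma\to S^n(1)$, $n\geq3$, be a full branched minimal immersion by first eigenfunctions, and let $\phi:\Sigma\to S^2(1)$ be holomorphic of degree $d\geq1$. Then $\Area(f)<4\pi d$. In particular, $\Area(f)<4\pi d_\gamma$.
\end{lemma}

\begin{proof}
By Hersch's lemma we may assume that $\phi$ has mean zero for the metric induced by $f$. Then (\ref{poincare}) gives $2\Area(f)\leq8\pi d$. If equality holds, then $\Delta\phi+2\phi=0$ and so $|\nabla\phi|^2=2$. Hence $\phi$ is a local isometry and the metric has curvature $1$. By the Gauss equation $f$ is totally geodesic, which contradicts $n\geq3$.
\end{proof}

\subsection{Representations of small dimension}

For triangular groups, the following lemma removes the numerical hypotheses from the result on invariant eigenfunctions in \cite[\S3.1]{ros}.

\begin{lemma}\label{nodal}
Let $H\leq\Aut(\Sigma)$ be triangular and not cyclic. Then no nonzero first eigenfunction of a conformal metric on $\Sigma$ is $H$-invariant.
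\end{lemma}

\begin{proof}
Let $u$ be such an eigenfunction. By Courant's theorem, the sets $D_\pm=\{\pm u>0\}$ are connected. Every zero of $u$ lies in the closure of both, by the maximum principle and unique continuation. So the images $E_\pm$ of $D_\pm$ in the sphere $\Sigma/H$ are disjoint domains, and the complement of each is the closure of the other. It follows that both are open discs. One of them, say $E_+$, contains at most one of the three branch values. Then $D_+\to E_+$ is a connected regular covering of a disc, with group $H$, branched over at most one point. Hence $H$ is cyclic.
\end{proof}

\begin{corollary}\label{small}
Let $G$ have signature $(2,3,11)$, or let $G$ have signature $(2,5,6)$ and assume $\Lambda_1(\Sigma)\geq4\pi(\gamma-1)$. Then the first eigenspace of a $G$-invariant conformal metric has no $G$-invariant subspace of dimension $1$, $2$ or $3$. In the second case, $\gamma\geq9$.
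\end{corollary}

\begin{proof}
Let $W$ be such a subspace and let $\bar G\leq O(3)$ be the group induced on it. Recall that a finite subgroup of $O(3)$ is solvable or isomorphic to $A_5$ or $A_5\times\Z_2$. For signature $(2,3,11)$, Lemma \ref{groups} shows that $\bar G$ is trivial, against Lemma \ref{nodal}.

For signature $(2,5,6)$, (\ref{41}) gives $\gamma\leq40$, so $|G|=15(\gamma-1)<600$. By Lemma \ref{groups}, $G$ is not solvable. As $A_5$ has no element of order $6$, we get $|G|\geq120$ and $\gamma\geq9$.

If $\bar G$ is solvable, it has order at most $2$. The kernel of $G\to\bar G$ is then a nonsolvable group with signature $(2,5,6)$ or $(3,5,5)$, again against Lemma \ref{nodal}. Otherwise $G$ maps onto $A_5$, with kernel $H$. The generators map to elements of orders $2,5,3$, since in any other case the image would be cyclic or dihedral. By the Riemann--Hurwitz formula, $\Sigma/H$ is a sphere. Theorem \ref{unique} now gives $\Lambda_1(\Sigma)\leq8\pi|G|/60=2\pi(\gamma-1)$, a contradiction.
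\end{proof}

\subsection{Surfaces of large genus}

For hyperbolic metrics, the bound $\lambda_1\leq\frac14+o(1)$ is due to Huber \cite{huber} and Cheng \cite{cheng}, who use test functions supported in large balls. To treat an arbitrary conformal metric we average over the center of the ball. This amounts to mapping $\Sigma$ into the unit sphere of $L^2(\Sigma)$, a device related to the spherical volume of Besson, Courtois and Gallot \cite{bcg} and to the work of Song \cite{song}. Concentration of the metric is controlled by a local use of Hersch's lemma.

\begin{proof}[\bf Proof of Theorem \ref{growth}]
Write $\Sigma=\Hy/\Gamma$. Distances, balls, gradients and the measures $dx$, $dy$ refer to the hyperbolic metric, whose area is $4\pi(\gamma-1)$. Take a conformal metric of area $1$, with area measure $\mu$ and first eigenvalue $\lambda$.

\medskip
{\bf Claim.} {\it There is a universal constant $C$ such that $\lambda\,\mu(B(y,R))\leq Ce^R$ for all $y\in\Sigma$ and $R>0$.}
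\medskip

Fix $\varepsilon>0$ such that $4\varepsilon$ is less than the Margulis constant of $\Hy$. The elements of $\Gamma$ that move a given lift $\tilde y$ of $y$ by less than $4\varepsilon$ generate a trivial or infinite cyclic group $\Gamma_0$. The ball $B(y,2\varepsilon)$ embeds in $\Hy/\Gamma_0$, which is conformally a disc or an annulus. So there is an injective conformal map $\phi:B(y,2\varepsilon)\to S^2(1)$. By Hersch's lemma we may assume $\int_B\phi\,d\mu=0$, where $B=B(y,\varepsilon)$.

Let $0\leq\chi\leq1$ be equal to $1$ on $B$ and to $0$ outside $B(y,2\varepsilon)$, with $|\nabla\chi|\leq1/\varepsilon$. Then $\Var_\mu(\chi\phi)\geq\min_c\int_B|\phi-c|^2d\mu=\mu(B)$, and (\ref{poincare}) yields
\[
\lambda\,\mu(B)\leq\int\big(\chi^2|\nabla\phi|^2+|\nabla\chi|^2\big)dx\leq8\pi+\frac{2\pi(\cosh2\varepsilon-1)}{\varepsilon^2}.
\]
A ball of radius $R$ in $\Hy$, and hence in $\Sigma$, is covered by at most
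\[
\frac{\cosh(R+\varepsilon/2)-1}{\cosh(\varepsilon/2)-1}
\]
balls of radius $\varepsilon$. The claim follows.

\medskip
Let $\varphi(r)$ be the first Dirichlet eigenfunction of a ball of radius $R$ in $\Hy$, extended by zero and normalized by $\int_{\Hy}\varphi^2=1$. Its eigenvalue is at most $\frac14+\frac{\pi^2}{R^2}$. Indeed, if $\psi=\sin(\pi r/R)$ and $v=\psi/\sqrt{\sinh r}$, an integration by parts gives
\[
\int_0^Rv'^2\sinh r\,dr=\int_0^R\Big(\psi'^2+\frac{\psi^2}4-\frac{\psi^2}{4\sinh^2r}\Big)dr\leq\Big(\frac14+\frac{\pi^2}{R^2}\Big)\int_0^Rv^2\sinh r\,dr.
\]
For $y\in\Sigma$ define a Lipschitz function on $\Sigma$ by
\[
u_y(x)=\Big(\sum_{g\in\Gamma}\varphi\big(\operatorname{dist}(\tilde x,g\tilde y)\big)^2\Big)^{1/2}.
\]
It vanishes outside $B(y,R)$. By the Cauchy--Schwarz inequality, $|\nabla u_y|^2\leq\sum_g\varphi'(\operatorname{dist}(\tilde x,g\tilde y))^2$ almost everywhere. Unfolding the integrals in $y$, we obtain
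\begin{equation}\label{unfold}
\begin{gathered}
\int_\Sigma u_y(x)^2dy=1\quad\text{for every }x,\\
\int_\Sigma\int_\Sigma|\nabla u_y|^2dx\,dy\leq4\pi(\gamma-1)\Big(\frac14+\frac{\pi^2}{R^2}\Big).
\end{gathered}
\end{equation}
Since $(\int u_y\,d\mu)^2\leq\mu(B(y,R))\int u_y^2d\mu$, the claim and (\ref{poincare}) give
\[
\lambda\int u_y^2d\mu=\lambda\Var_\mu(u_y)+\lambda\Big(\int u_y\,d\mu\Big)^2\leq\int|\nabla u_y|^2dx+Ce^R\int u_y^2d\mu.
\]
We integrate in $y$ and use (\ref{unfold}). This proves (\ref{growthineq}).

The choice $R=\frac12\log\gamma$ gives $\Lambda_1(\gamma)\leq\pi\gamma+O(\gamma/\log^2\gamma)$. Conversely, for every $\delta>0$ and every large $\gamma$ there is a closed hyperbolic surface of genus $\gamma$ with $\lambda_1\geq\frac14-\delta$, see \cite{hm,am}. Therefore $\liminf\Lambda_1(\gamma)/\gamma\geq\pi$.
\end{proof}

\section{Equivariant harmonic maps and branch points}

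A map $f:\Sigma\to\R^{n+1}$ is \emph{$G$-equivariant} if there is a representation $\rho:G\to O(n+1)$ with $f\circ g=\rho(g)f$ for all $g\in G$. The span of the image is invariant, so we can always assume that $f$ is full.

\subsection{Harmonic maps}

Let $\Lambda_1(\Sigma,G)$ be the supremum of $\bar\lambda_1$ over the $G$-invariant conformal metrics.

\begin{theorem}[{Vinokurov \cite[Theorem 1.2 and Corollary 1.4]{vino}; see also \cite{kkms}}]\label{exist}
Let $G\leq\Aut(\Sigma)$ be finite. Assume that no point is fixed by all of $G$, or that $\Lambda_1(\Sigma,G)>8\pi$. Then there is a nonconstant smooth $G$-equivariant harmonic map $f:\Sigma\to S^n(1)$ such that the metric $\frac12|\nabla f|^2ds_0^2$ has $\lambda_1=2$.
\end{theorem}

There are quasiplatonic surfaces whose automorphism group is cyclic and fixes a point. To include them we prove an equivariant version of Petrides' inequality $\Lambda_1(\Sigma)>8\pi$, \cite{petrides}. As in his proof, we perturb a round metric concentrated near one point.

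\begin{lemma}\label{8pi}
If $\gamma\geq1$ and a finite group $G\leq\Aut(\Sigma)$ fixes a point $p$, then $\Lambda_1(\Sigma,G)>8\pi$.
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it A coordinate around $p$.} Let $\eta$ be a meromorphic $1$-form whose only pole is a double pole at $p$. It has no residue, so it defines a class in $H^1(\Sigma,\C)$. After subtracting a holomorphic form, this class is $[\bar\omega]$ with $\omega$ holomorphic. We have $\omega\neq0$, since otherwise $\eta$ would be the differential of a function of degree one.

These conditions determine $\eta$ up to a factor, so $G$ acts on $\eta$ by a character. Near $p$ we have $\eta=dw$, and by averaging we can assume that $G$ acts on $w$ by the same character. After multiplying $\eta$ and $w$ by a small constant, $w$ identifies an invariant closed disc $U$ around $p$ with $\{|w|\geq1\}\cup\{\infty\}$. We write $w=e^{t+i\theta}$, $t\geq0$. The group acts on $U$ by rotations in $\theta$.

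Let $\tilde\eta$ be equal to $\eta$ outside $U$ and to $d(1/\bar w)$ in $U$. Since $w=1/\bar w$ on $\partial U$, this is a closed form in the class $[\bar\omega]$. Hence
\[
i\int_{\Sigma\setminus U}\eta\wedge\bar\eta-2\pi=i\int_\Sigma\tilde\eta\wedge\bar{\tilde\eta}=i\int_\Sigma\bar\omega\wedge\omega<0.
\]
So there is $\beta>1$ such that the closed forms $\alpha=\operatorname{Re}(e^{i\theta_0}\eta)$ satisfy $\int_{\Sigma\setminus U}|\alpha|^2dA=\pi/\beta$. On $\partial U$ we have $\alpha=d\cos(\theta+\theta_0)$.

Let $u$ be a smooth function on $\Sigma$, and write its first Fourier mode on $\partial U$ as $A\sin(\theta+\theta_0)$. By Stokes' theorem, $|\int_{\Sigma\setminus U}du\wedge\alpha|=\pi|A|$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{outside}
\int_{\Sigma\setminus U}|\nabla u|^2dA\geq\beta\pi A^2.
\end{equation}

{\bf Step 2.} {\it A measure on the half-line.} For functions on $[0,\infty)$ put
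\[
Q_1(v)=\int_0^\infty(v'^2+v^2)dt+\beta v(0)^2,\qquad Q_k(v)=\int_0^\infty(v'^2+k^2v^2)dt\quad(k\neq1).
\]
Choose $T$ such that $\delta=1-\tanh T<\min\{\beta-1,\frac13\}$. Let $\nu$ be the image of the measure $\sech^2(t-T)dt$ on $\R$ under $t\mapsto\max\{t,0\}$. It has mass $2$ and an atom of mass $\delta$ at $0$. The round sphere has $\lambda_1=2$, and applying this to $v(\max\{t,0\})$ we get $Q_0(v)\geq2\Var_\nu(v)$.

For nonzero $v\in H^1(0,\infty)$, an integration by parts gives
\[
Q_1(v)-2\int v^2d\nu=\int_0^\infty\big(v'+\tanh(t-T)\,v\big)^2dt+(\beta-1-\delta)v(0)^2>0.
\]
For $k\geq2$ we have $Q_k(v)\geq v(0)^2+3\int v^2dt\geq3\int v^2d\nu$. Since the inclusion $H^1(0,\infty)\to L^2(\nu)$ is compact, there is $c>1$ such that $Q_k(v)\geq2c^2\int v^2d\nu$ for all $k\geq1$.

Define $\nu_c$ by $\int v\,d\nu_c=c\int v(t/c)\,d\nu(t)$. It has mass $2c$. The function $\tilde v(t)=v(t/c)$ satisfies $Q_0(\tilde v)=Q_0(v)/c$ and $Q_k(\tilde v)\leq c\,Q_k(v)$. Therefore
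\begin{equation}\label{modes}
Q_0(v)\geq2\Var_{\nu_c}(v),\qquad Q_k(v)\geq2\int v^2d\nu_c\quad(k\geq1).
\end{equation}

{\bf Step 3.} {\it Conclusion.} The measure $\mu=\nu_c\times d\theta$ on $U$ is $G$-invariant and has mass $4\pi c$. Expanding $u$ in a Fourier series in $\theta$ and using (\ref{outside}) and (\ref{modes}), we obtain $\int_\Sigma|\nabla u|^2dA\geq2\Var_\mu(u)$.

Now $\mu$ is the sum of a bounded density and a multiple of the measure $d\theta$ on $\partial U$. Spread the latter over a thin annulus, smooth the result, and add a small positive invariant density. This gives smooth $G$-invariant conformal metrics whose area measures $\mu_j$ converge to $\mu$ in the norm of quadratic forms on $H^1(\Sigma)$. On functions with $\int u\,d\mu=0$, the Dirichlet integral controls the $H^1$ norm. Hence $\Var_{\mu_j}(u)\leq(\frac12+o(1))\int|\nabla u|^2dA$ uniformly in $u$, and $\Lambda_1(\Sigma,G)\geq8\pi c$.
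\end{proof}

\subsection{Hopf differentials}

If $f$ is harmonic, $\Omega_1(f)=\langle f_z,f_z\rangle dz^2$ is holomorphic, and it vanishes exactly when $f$ is conformal. In that case $\Omega_2(f)$ is a holomorphic quartic differential. In \cite{ros} these differentials are shown to vanish by comparing their number of zeros with the size of an orbit. It is more efficient to use the zeros that are forced at the fixed points.

The first part of the next lemma expresses the classical rigidity of triangle groups. Rigidity of this kind was used to produce minimal surfaces in spheres by Song \cite{song} and by Ancona, Labourie, Roig-Sanchis and Toulisse \cite{alrt}.

\begin{lemma}\label{hopf}
Let $G$ be triangular and let $f:\Sigma\to S^n(1)$ be a $G$-equivariant harmonic map. Then $\Omega_1(f)=0$. If the signature is $(2,3,r)$ or $(3,3,r)$, then also $\Omega_2(f)=0$.
\end{lemma}

\begin{proof}
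Both differentials are $G$-invariant. A nonzero invariant holomorphic $k$-differential has $2k(\gamma-1)$ zeros. At a point with stabilizer of order $m$, its order of vanishing is congruent to $-k$ modulo $m$, and so it is at least $m\lceil k/m\rceil-k$. Adding over the three special orbits and using (\ref{RH}), we get
\[
\lceil k/p\rceil+\lceil k/q\rceil+\lceil k/r\rceil\leq k.
\]
This is false for $k=2$. It is false for $k=4$ when $p,q\leq3$.
\end{proof}

\subsection{Branched minimal surfaces}

Let $f:\Sigma\to S^n(1)$ be a branched minimal immersion with total branching order $b$, Gauss curvature $K$ and second fundamental form $\sigma$. We use the induced metric, and a bar denotes the mean value over $\Sigma$. The Gauss equation and the Gauss--Bonnet formula are
\begin{equation}\label{GB}
K=1-\tfrac12|\sigma|^2,\qquad\int_\Sigma K\,dA=2\pi\big(b-2(\gamma-1)\big).
\end{equation}
Near a branch point, $f_z$ is a power of $z$ times a smooth nonvanishing vector. So the oriented tangent plane extends smoothly to all of $\Sigma$; see \cite{et} for these facts. If $e_1,e_2$ is a positive orthonormal tangent frame, the \emph{Gauss map}
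\[
N=f\wedge e_1\wedge e_2
\]
is therefore a smooth map from $\Sigma$ to the unit sphere of $\bigwedge^3\R^{n+1}$.

In \cite{ros}, branch points are excluded by combining (\ref{GB}) with $K\leq1$. We improve this inequality by using $N$ as a test map. For $n=3$, $N$ is Lawson's polar surface \cite{lawson}, which is minimal, and Theorem \ref{unique} applies to it. In higher codimension $N$ is no longer minimal, but its mean curvature is bounded, and the conformal area argument of Li and Yau \cite{liyau} loses only a factor $2$.

\begin{theorem}\label{gap}
Let $f:\Sigma\to S^n(1)$, $n\geq3$, be a full branched minimal immersion by first eigenfunctions. Then $\overline K\leq\frac12$. Consequently,
\[
b-2(\gamma-1)\leq\frac{\Area(f)}{4\pi}<d_\gamma.
\]
\end{theorem}

\begin{proof}
We compute away from the branch points. Put $A=\sigma(e_1,e_1)=-\sigma(e_2,e_2)$ and $B=\sigma(e_1,e_2)$, so that $|\sigma|^2=2(|A|^2+|B|^2)$. The derivatives $N_i=dN(e_i)$ are
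\[
N_1=f\wedge(A\wedge e_2+e_1\wedge B),\qquad N_2=f\wedge(B\wedge e_2-e_1\wedge A).
\]
Thus $\langle N_i,N_j\rangle=\frac12|\sigma|^2\delta_{ij}$. We differentiate again. The terms that contain a derivative of $f$ cancel by minimality, and those that contain $\nabla^\perp\sigma$ cancel by the Codazzi equation. What remains is
\[
\Delta N=-|\sigma|^2N+4f\wedge A\wedge B.
\]
The last term is orthogonal to $N,N_1,N_2$, and its length is at most $4|A||B|\leq|\sigma|^2$.

Take $a\in\bigwedge^3\R^{n+1}$ with $|a|<1$. Let $x=\langle a,N\rangle$, and let $y$ be the length of the component of $a$ orthogonal to $N,N_1,N_2$. Then
\[
|\nabla x|^2=\tfrac12|\sigma|^2\big(|a|^2-x^2-y^2\big),\qquad\Delta x\geq-|\sigma|^2(x+y).
\]
It follows that
\begin{align*}
|\sigma|^2\frac{1-|a|^2}{(1+x)^2}-2\Delta\log(1+x)
&\leq|\sigma|^2\Big(\frac{1-x^2-y^2}{(1+x)^2}+\frac{2(x+y)}{1+x}\Big)\\
&=|\sigma|^2\Big(2-\Big(1-\frac y{1+x}\Big)^2\Big)\leq2|\sigma|^2.
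\end{align*}
Since $\log(1+x)$ is smooth on $\Sigma$, integration gives
\begin{equation}\label{mobius}
\int_\Sigma|\sigma|^2\frac{1-|a|^2}{(1+x)^2}\,dA\leq2\int_\Sigma|\sigma|^2dA.
\end{equation}

A conformal transformation $F$ of the unit sphere of $\bigwedge^3\R^{n+1}$ multiplies the metric by $(1-|a|^2)/(1+\langle a,\cdot\rangle)^2$, for some $|a|<1$. So the left-hand side of (\ref{mobius}) is $\int|\nabla(F\circ N)|^2dA$. The map $N$ is not constant, because $f$ is full and $n\geq3$. It is real analytic away from the branch points, so its level sets have measure zero. By Hersch's lemma we can choose $F$ such that $F\circ N$ has mean zero. Then (\ref{poincare}) and (\ref{mobius}) give $2\Area(f)\leq2\int|\sigma|^2dA$, that is, $\overline K\leq\frac12$. The last assertion follows from (\ref{GB}) and Lemma \ref{strict}.
\end{proof}

\begin{remark}
For full harmonic maps into $S^n(1)$, Karpukhin \cite{karpukhin} proved that $b\leq(n+1)(\gamma-1)$ unless the map is totally isotropic, and he gave a bound involving the area in the isotropic case. Theorem \ref{gap} uses the spectral hypothesis to obtain $b\leq\frac52(\gamma-1)+1$ for every $n\geq 3$.
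\end{remark}

Two of the thirteen signatures need a better constant. The map $\Phi$ in the next proof is a real analogue of the test maps of Ros \cite{rosthree}.

\begin{theorem}\label{third}
Let $f:\Sigma\to S^n(1)$ be a full $G$-equivariant branched minimal immersion by first eigenfunctions, where $G\leq\Aut(\Sigma)$. If $\R^{n+1}$ has no $G$-invariant subspace of dimension $1$, $2$ or $3$, then $\overline K\leq\frac13$.
\end{theorem}

\begin{proof}
The symmetric matrix $M=\overline{ff^t}$ is positive definite, has trace $1$ and commutes with $G$. Choose coordinates in which it is diagonal, with entries $M_i$, and put $m=\tr M^2$.

\medskip
{\bf Case 1.} $m\leq\frac15$. Let $\Phi=\frac43ff^t+e_1e_1^t+e_2e_2^t$. The entries of $e_1e_1^t+e_2e_2^t$ are $\langle\nabla f_i,\nabla f_j\rangle$, so this matrix has mean $2M$. Also,
\[
d\Phi(e_i)=\tfrac13(e_if^t+fe_i^t)+\sum_j\big(\sigma(e_i,e_j)e_j^t+e_j\sigma(e_i,e_j)^t\big).
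\]
In the norm $|\Phi|^2=\tr\Phi^2$ we therefore have
\[
|\Phi|^2=\tfrac{34}9,\qquad|\overline\Phi|^2=\tfrac{100}9\,m,\qquad|\nabla\Phi|^2=\tfrac49+2|\sigma|^2.
\]
Now (\ref{poincare}) gives $\overline{|\sigma|^2}\geq(32-100m)/9\geq\frac43$, and so $\overline K\leq\frac13$.

\medskip
{\bf Case 2.} $m>\frac15$. The largest eigenvalue of $M$ exceeds $\frac15$. Its eigenspace $W$ is invariant and has dimension at most $4$. By hypothesis, $W$ is irreducible of dimension $4$, and so this eigenvalue is at most $\frac14$. The remaining eigenvalues have sum less than $\frac15$ and multiplicity at least $4$. Hence each of them is less than $\frac1{20}$.

Let $\tau=\overline N$. Applying (\ref{poincare}) to $N$ we get $\overline{|\sigma|^2}\geq2(1-|\tau|^2)$, that is, $\overline K\leq|\tau|^2$. To estimate $\tau$, let $\xi_{jk}$ be the components of $e_1\wedge e_2$, so that $\xi_{jk}\,dA=df_j\wedge df_k$. By Stokes' theorem, $\int f_i\,df_j\wedge df_k$ is alternating in $i,j,k$. Hence $\overline{f_i\xi_{jk}}=\tau_{ijk}/3$. The functions $f_i$ are orthogonal, and Bessel's inequality gives $\sum_i\tau_{ijk}^2/(9M_i)\leq\overline{\xi_{jk}^2}$. Adding over $j<k$,
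\begin{equation}\label{bessel}
\sum_{i<j<k}\tau_{ijk}^2\Big(\frac1{M_i}+\frac1{M_j}+\frac1{M_k}\Big)\leq9.
\end{equation}
The $3$-vector $\tau$ is $G$-invariant, because $G$ preserves the orientation of $\Sigma$. The representation $\bigwedge^3W\cong W\otimes\det W$ is irreducible of dimension $4$, so $\tau$ has no component in it. Thus every nonzero term of (\ref{bessel}) has weight at least $4+4+20=28$. We conclude that $\overline K\leq|\tau|^2\leq\frac9{28}<\frac13$.
\end{proof}

\section{Minimal immersions of quasiplatonic surfaces}

We begin with the examples that show the sharpness of Theorems \ref{main} and \ref{quasi}. They are branched double coverings. On such a covering, with a metric pulled back from the base, the spectrum splits into an even and an odd part, and the even part is the spectrum of the base.

\begin{theorem}\label{tori}
For every large even $k$ there is a surface $\Sigma_k$ of genus $1+k^2/2$, with an automorphism group of signature $(2,3,12)$, on which every branched minimal immersion by first eigenfunctions has $k^2$ branch points and is not totally geodesic.
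\end{theorem}

\begin{proof}
Let $\zeta=e^{i\pi/3}$, $L=\Z+\Z\zeta$, $T=\C/kL$ and $P=L/kL\subset T$. The $k^2$ points of $P$ have sum zero. By Abel's theorem, there is an elliptic function $\psi$ with divisor $\sum_{x\in P}[x]-k^2[0]$. Let $\Sigma_k$ be the double covering $y^2=\psi$ of $T$. It is branched exactly over $P$, so its genus is $1+k^2/2$.

The maps $g(z)=\zeta^jz+x$, $x\in P$, form a group of order $6k^2$ that acts on $T$ with signature $(2,3,6)$. The divisor of $(\psi\circ g)/\psi$ is twice $\frac{k^2}2\big([0]-[g^{-1}(0)]\big)$, and the latter divisor is principal because $k$ divides $k^2/2$. So $(\psi\circ g)/\psi$ is a square and $g$ lifts to $\Sigma_k$. The lifts form a group of order $12k^2$ and signature $(2,3,12)$.

Pull the metric $|dz|^2$ back to $\Sigma_k$. The torus is tiled by regular hexagons centered at the points of $P$. The preimage of a hexagon is connected, and its isometry type does not depend on $k$. Let $c_0>0$ be its first nonzero Neumann eigenvalue. An odd function has mean zero on each of these preimages, so all odd eigenvalues are at least $c_0$. On the other hand, $\lambda_1(T)=16\pi^2/(3k^2)$. Hence $\lambda_1(\Sigma_k)=\lambda_1(T)$ for large $k$.

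After rescaling, the equilateral torus $T$ has a full isometric minimal immersion into $S^5(1)$ by first eigenfunctions. Its composition with $\Sigma_k\to T$ is therefore by first eigenfunctions. By Theorem \ref{unique}, any other branched minimal immersion of $\Sigma_k$ by first eigenfunctions induces the same metric. This metric is flat and has $k^2$ cone points.
\end{proof}

\begin{lemma}\label{icosa}
The double covering of $S^2(1)$ branched over the vertices of a regular icosahedron is by first eigenfunctions.
\end{lemma}

\begin{proof}
We must show that $\int|\nabla u|^2dA\geq2\int u^2dA$ for smooth odd functions $u$. The sphere is tiled by twelve regular pentagons centered at the branch values. Their inradius $r_0$ and circumradius $r_1$ satisfy $\cos2r_0=1/\sqrt5$ and $\cos r_1=\cot\frac\pi5\cot\frac\pi3=0.794\ldots$ So $r_0>\frac\pi6$ and $\cos r_1>\frac79$. On the preimage of a pentagon we use polar coordinates $0\leq\theta\leq4\pi$, $0\leq r\leq R(\theta)$.

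The function $h(r)=\frac14(9\cos r-7)$ satisfies $0\leq h\leq\frac12$ on $[0,r_1]$, and $h\leq\frac14\leq\frac12\sin r$ on $[\frac\pi6,r_1]$. Expand $(u_r\sin r-hu)^2/\sin r\geq0$ and integrate by parts along a ray. Since $u$ vanishes at the center and $h(R(\theta))\geq0$, we get
\begin{align*}
\int_0^{R(\theta)}u_r^2\sin r\,dr&\geq\int_0^{R(\theta)}\Big(\frac94\sin r-\frac{h^2}{\sin r}\Big)u^2dr\\
&\geq2\int_0^{R(\theta)}u^2\sin r\,dr-\int_0^{\pi/6}\frac{u^2}{4\sin r}\,dr.
\end{align*}
For $r\leq\frac\pi6$, the relation $u(r,\theta+2\pi)=-u(r,\theta)$ implies $\int u_\theta^2d\theta\geq\frac14\int u^2d\theta$. After integrating in $\theta$, the angular energy $\iint u_\theta^2/\sin r\,dr\,d\theta$ therefore compensates the last term. Adding over the pentagons proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{quasi}]
Theorem \ref{exist} and Lemma \ref{8pi} provide a full $G$-equivariant harmonic map $f$ whose associated metric has $\lambda_1=2$. By Lemma \ref{hopf} it is conformal, so it is a branched minimal immersion by first eigenfunctions. Item i) is Theorem \ref{unique}, and item ii) is contained in Lemma \ref{hopf}.

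We prove iii). The signature is one of those in (\ref{table}). Suppose that $f$ has a branch point. The set of branch points is invariant, so $b\geq\oo(G)$ and
\begin{equation}\label{excess}
\ee(G)\leq b-2(\gamma-1)=\frac1{2\pi}\int_\Sigma K\,dA.
\end{equation}
Assume that $n\geq3$. Theorem \ref{gap} gives
\begin{equation}\label{key}
\ee(G)\leq\frac{\Lambda_1(\Sigma)}{8\pi}<d_\gamma.
\end{equation}
We reach a contradiction in each of three cases.

\medskip
{\bf Case (i)} $\ee(G)\geq\gamma-1$. Then $\gamma-1<d_\gamma$, so $\gamma\leq3$. By Remark \ref{low} and (\ref{table}), $\ee(G)\geq2(\gamma-1)\geq d_\gamma$. This contradicts (\ref{key}).

\medskip
{\bf Case (ii)} {\it Signature $(2,4,7)$.} There is an integer $j$ with $|G|=56j$, $\gamma=3j+1$ and $\ee(G)=2j$. By (\ref{key}), $2j<\lfloor(3j+4)/2\rfloor$, so $j\leq2$. Groups of order $56$ or $112$ are solvable, which contradicts Lemma \ref{groups}.

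\medskip
{\bf Case (iii)} {\it Signature $(2,3,11)$ or $(2,5,6)$.} For the second signature, (\ref{key}) gives $\Lambda_1(\Sigma)\geq4\pi(\gamma-1)$. So Corollary \ref{small} applies to both signatures, and the hypothesis of Theorem \ref{third} holds. Together with (\ref{excess}) and Lemma \ref{strict}, this yields
\[
\ee(G)\leq\frac{\Area(f)}{6\pi}<\frac{\gamma+3}3.
\]
For $(2,3,11)$ we have $\ee(G)=\frac25(\gamma-1)$, so $\gamma<21$, against Lemma \ref{groups}. For $(2,5,6)$ we have $\ee(G)=\frac12(\gamma-1)$, so $\gamma<9$, against Corollary \ref{small}.

\medskip
Hence $f$ is unbranched if $n\geq3$. If $n=2$, then, up to a reflection, $f$ is holomorphic of some degree $d$. In this case $b=2d+2(\gamma-1)>0$, and (\ref{excess}) gives
\begin{equation}\label{degree}
\ee(G)\leq2d,\qquad\Lambda_1(\Sigma)=8\pi d.
\end{equation}
By (\ref{table}), $\Lambda_1(\Sigma)\geq\frac85\pi(\gamma-1)$. Theorem \ref{growth} then bounds $\gamma$. There are only finitely many quasiplatonic surfaces of each genus, and iii) follows.

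The last assertion of the theorem is proved below, together with Theorem \ref{main} ii).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
i) The signature lies in the left half of (\ref{table}), and it has the form $(2,3,r)$ unless $|G|=40(\gamma-1)$. By items ii) and iii) of Theorem \ref{quasi}, it is enough to show that $n=2$ happens only for the two curves in the statement.

So let $f:\Sigma\to S^2(1)$ be holomorphic of degree $d$, by first eigenfunctions, and equivariant with respect to $\rho:G\to SO(3)$. By (\ref{degree}) and Theorem \ref{bounds},
\[
\ee(G)\leq2d\leq\gamma+3,\qquad\text{and}\qquad d<d_\gamma\ \text{ if }\gamma\geq3.
\]
For the signatures $(2,3,7)$, $(2,3,8)$ and $(2,4,5)$ we get $4(\gamma-1)\leq\gamma+3$. Then $\gamma=2$ and $\Sigma$ is the Bolza curve. For the other three signatures, $\gamma\geq4$ by Remark \ref{low}. The signature $(2,3,9)$ would give $\gamma-1\leq d<d_\gamma$, which is impossible, and $(2,3,11)$ is excluded by Corollary \ref{small}.

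There remains $(2,3,10)$. The orbits have $3$, $10$, $15$ or $30$ times $\gamma-1$ points, and $0<b\leq3\gamma+1<6(\gamma-1)$. So the branch points of $f$ are simple and form the smallest orbit, and $d=(\gamma-1)/2$. Then $\Lambda_1(\Sigma)=4\pi(\gamma-1)$, and (\ref{41}) gives $d\leq19$.

Let $c\in G$ be the generator of order $10$, and let $H$ be the normal closure of the involution $\iota=c^5$. Since $c$ fixes a simple branch point, $\rho(c)$ has order $5$. The group $G/H$ is a quotient of the $(2,3,5)$ triangle group, which is the simple group $A_5$, and it maps onto $\rho(G)\neq1$. Hence $\rho(G)\cong A_5$, $H=\ker\rho$ and $|H|=|G|/60=d$. Thus $f$ is the quotient map by $H$, and its branch values are the vertices of a regular icosahedron. We must show that $|H|=2$.

\medskip
{\bf Claim.} {\it The element $c^2$ centralizes $H$.}
\medskip

Let $F\leq H$ be the subgroup of elements that commute with $c^2$, and suppose $F\neq H$. Since $\iota\in F$ and $|H|\leq19$, the order of $F$ is even and at most $8$. As $c^2$ has order $5$, we have $|H|\equiv|F|\pmod5$, and so $[H:F]\equiv1\pmod5$. This forces $|F|=2$ and $|H|=12$. But the five groups of order $12$ have automorphism groups of order $4$, $12$ or $24$, so none has an automorphism of order $5$. The claim follows.

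\medskip
By the claim, $G$ acts on $H$ by conjugation through a quotient $\bar G$ of the $(2,3,2)$ triangle group $S_3$. In $\bar G$, the elements $c$ and $\iota$ have the same image.

Suppose that $\bar G=S_3$. Then all conjugates of $\iota$ map to transpositions, and $H$ maps onto $S_3$. Let $H_1\leq H$ be the preimage of a subgroup of order $2$. The map $\Sigma/H_1\to S^2(1)$ has degree $3$ and twelve simple branch points, so $\Sigma/H_1$ has genus $4$. This map is by first eigenfunctions, because eigenfunctions lift to $\Sigma$. Since $d_4=3$, this contradicts Theorem \ref{bounds} ii).

Therefore $\bar G$ is a proper quotient of $S_3$, and it is generated by the image of $c$. As $c$ commutes with $\iota$, it follows that $\iota$ is central in $G$. So $H=\{1,\iota\}$ and $\Sigma$ is the icosahedral curve.

\medskip
ii) Both curves have a holomorphic map of degree $2$ to $S^2(1)$ by first eigenfunctions. For the Bolza curve this is the theorem of Nayatani and Shoda \cite{ns}, and for the icosahedral curve it is Lemma \ref{icosa}. By Theorem \ref{unique}, every minimal immersion of these curves by first eigenfunctions has area $8\pi$. By Lemma \ref{strict} it maps onto a great $2$-sphere, and so it has branch points.

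The surfaces $\Sigma_k$ of Theorem \ref{tori} have a group of $24(\gamma-1)$ automorphisms and no unbranched minimal immersion by first eigenfunctions. By i), this group is all of $\Aut(\Sigma_k)$. Its signature is $(2,3,12)$, so its smallest orbit has $2(\gamma-1)$ points. This proves ii) and the last assertion of Theorem \ref{quasi}.
\end{proof}

\section{The Klein quartic}

The Klein quartic $\K$ is the plane curve $x^3y+y^3z+z^3x=0$. We use three facts from Ros \cite[Theorem 2]{ros} about its equivariant minimal immersion by first eigenfunctions $f:\K\to S^7(1)$. It is unbranched, the representation of $\Aut(\K)$ on $\R^8$ is irreducible, and $\Area(f)<10.834\pi$. The last bound comes from the inequality $\Lambda_1(3)\leq16(4-\sqrt7)\pi$ of \cite{rosthree}.

By Li and Yau \cite{liyau}, a minimal surface in a sphere with a point of multiplicity $k$ has area at least $4\pi k$. We improve this bound by estimating the remainder term in the monotonicity formula.

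\begin{theorem}\label{density}
Let $f:\Sigma\to S^n(1)$ be an unbranched minimal immersion, and let $a\in S^n(1)$ be a point with $k$ preimages. If $m$ is the mean value of $\langle f,a\rangle^2$, then
\[
4\pi k\leq\Big(1-\frac{(1-3m)^3}{(1-m)^2}\Big)\Area(f).
\]
\end{theorem}

\begin{proof}
Let $u=\langle f,a\rangle$ and $w=1-u^2-|\nabla u|^2$. Then $w\geq0$, since it is the squared length of the normal component of $a$. From $\Delta u=-2u$ we get, away from $f^{-1}(a)$,
\[
\Delta\log(1-u)=-1+\frac w{(1-u)^2}.
\]
At distance $r$ from a preimage of $a$ we have $1-u=\frac12|f-a|^2=\frac12r^2+O(r^3)$. We integrate outside small discs around these points and let the radii tend to zero. This gives
\begin{equation}\label{mono}
4\pi k=(1-X)\Area(f),\qquad X=\overline{w/(1-u)^2}.
\end{equation}
Integration by parts gives $\overline u=0$, $\overline{|\nabla u|^2}=2m$ and $\overline{u|\nabla u|^2}=\overline{u^3}$. As $u^3\leq u^2$, it follows that
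\[
\overline w=1-3m,\qquad\overline{(1-u)w}=1-3m+2\,\overline{u^3}\leq1-m.
\]
By H\"older's inequality, $(\overline w)^3\leq X\,\big(\overline{(1-u)w}\big)^2$. So $X\geq(1-3m)^3/(1-m)^2$, and the theorem follows from (\ref{mono}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{klein}]
The symmetric matrix $\overline{ff^t}$ has trace $1$ and commutes with an irreducible representation on $\R^8$. So it equals $\frac18I$, and $m=\frac18$ for every unit vector $a$. By Theorem \ref{density}, the number $k$ of preimages of any point satisfies
\[
4\pi k\leq\frac{267}{392}\Area(f)<\frac{267}{392}\cdot11\pi<8\pi.
\]
Hence $f$ is an injective immersion of a compact surface.
\end{proof}

We end with two problems that our arguments leave open.

\smallskip
a) {\it List the finitely many surfaces with $\oo(G)>2(\gamma-1)$ for which $n=2$.} Theorem \ref{main} does this when $|G|>24(\gamma-1)$.

\smallskip
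b) {\it Find the best constant in Theorem \ref{gap}.} The examples of Theorem \ref{tori} show that it cannot be less than $0$.

\begin{thebibliography}{99}\small

\bibitem{am} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

\bibitem{alrt} M. Ancona, F. Labourie, A. Roig-Sanchis and J. Toulisse, \emph{Minimal surfaces with negative curvature in large dimensional spheres}, preprint, 2025.

\bibitem{bcg} G. Besson, G. Courtois and S. Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991).

\bibitem{breuer} T. Breuer, \emph{Characters and automorphism groups of compact Riemann surfaces}, London Math. Soc. Lecture Note Ser. 280, Cambridge University Press, 2000.

\bibitem{broughton} S. A. Broughton, \emph{Classifying finite group actions on surfaces of low genus}, J. Pure Appl. Algebra 69 (1991).

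\bibitem{cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975).

\bibitem{ckm} D. Cianci, M. Karpukhin and V. Medvedev, \emph{On branched minimal immersions of surfaces by first eigenfunctions}, Ann. Global Anal. Geom. 56 (2019).

\bibitem{et} J.-H. Eschenburg and R. Tribuzy, \emph{Branch points of conformal mappings of surfaces}, Math. Ann. 279 (1988).

\bibitem{hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).

\bibitem{hm} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem{huber} H. Huber, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf kompakten Riemannschen Fl\"achen}, Comment. Math. Helv. 49 (1974).

\bibitem{karpukhin} M. Karpukhin, \emph{On the Yang--Yau inequality for the first Laplace eigenvalue}, Geom. Funct. Anal. 29 (2019).

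\bibitem{kkms} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

\bibitem{kv} M. Karpukhin and D. Vinokurov, \emph{The first eigenvalue of the Laplacian on orientable surfaces}, Math. Z. 301 (2022); arXiv:2106.00627.

\bibitem{lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem{liyau} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982).

\bibitem{mssv} K. Magaard, T. Shaska, S. Shpectorov and H. V\"olklein, \emph{The locus of curves with prescribed automorphism group}, RIMS K\^oky\^uroku 1267 (2002).

\bibitem{mr} S. Montiel and A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. 83 (1986).

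\bibitem{nadir} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. 6 (1996).

\bibitem{ns} S. Nayatani and T. Shoda, \emph{Metrics on a closed surface of genus two which maximize the first eigenvalue of the Laplacian}, C. R. Math. Acad. Sci. Paris 357 (2019).

\bibitem{petrides} R. Petrides, \emph{Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. 24 (2014).

\bibitem{rosonesided} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006).

\bibitem{rosthree} A. Ros, \emph{On the first eigenvalue of the Laplacian on compact surfaces of genus three}, J. Math. Soc. Japan 74 (2022).

\bibitem{roslarge} A. Ros, \emph{First eigenvalue of the Laplacian on compact surfaces for large genera}, arXiv:2211.15172.

\bibitem{ros} A. Ros, \emph{Minimal immersions by first eigenfunctions of Riemann surfaces with large conformal automorphism groups. The Klein quartic}, arXiv:2610.25592.

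\bibitem{song} A. Song, \emph{Random harmonic maps into spheres}, arXiv:2402.10287.

\bibitem{vino} D. Vinokurov, \emph{Conformal optimization of eigenvalues on surfaces with symmetries}, arXiv:2502.03756.

\bibitem{yy} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 7 (1980).

\end{thebibliography}

\end{document}
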